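\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\EE}{\mathbb E}
\newcommand{\Ecal}{\mathcal E}\newcommand{\Fcal}{\mathcal F}\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ocal}{\mathcal O}\newcommand{\Tcal}{\mathcal T}\newcommand{\Zcal}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}\newcommand{\fa}{\mathfrak a}\newcommand{\fp}{\mathfrak p}
\newcommand{\hhat}{\hat h}\newcommand{\e}{\epsilon}
\newcommand{\End}{\operatorname{End}}\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Norm}{\mathsf N}\newcommand{\im}{\operatorname{Im}}
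\newcommand{\Step}[2]{\par\medskip\noindent\textbf{Step #1: #2.}\enspace}

\begin{document}

\title[Abelian Variety Function Field Lehmer Estimates]
{Lehmer-Type Lower Bounds for the Canonical Height on Abelian Varieties Over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a geometrically simple abelian variety of dimension $g$ over the function field $\FF$ of a curve in characteristic zero. For $g\ge7$ we prove the Lehmer inequality
\[
\hhat(P)\ge\frac{c(A)}{[\FF(P):\FF]}
\]
for all algebraic points of positive canonical height. If $A$ has a place of toric rank $r\ge1$, then for every $g$ the bound holds with the degree raised to the power $2r/g+\e$. For an arbitrary abelian variety it holds with the square of the degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lehmer's problem asks whether a point of degree $D$ and positive height always has height at least $c/D$. For a geometrically simple abelian variety of dimension $g$, the standard estimates are
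\begin{align*}
\hhat(P)&\gg D^{-2g-1}(\log 2D)^{-2g}&&\text{over number fields (Masser, see \cite{GR}),}\\
\hhat(P)&\gg D^{-1/g-\e}&&\text{over number fields, with CM \cite{DH},}\\
\hhat(P)&\gg D^{-2g-3}(\log 2D)^{-2g}&&\text{over function fields \cite{Looper},}\\
\hhat(P)&\gg D^{-2}&&\text{over function fields, if $g=1$ \cite{Sil}.}
\end{align*}
Looper and Silverman \cite{LS} obtained the exponent $2$ for the Bernoulli part of the height on suitable abelian surfaces. The Lang--Silverman bounds of \cite{GG,LY} are of a different kind: they are uniform in the abelian variety, but involve the genus or gonality of the field.

The general estimates deteriorate as $g$ grows, although David and Hindry \cite{DH} predict that the true exponent is $1/g$. We remove this deterioration over function fields of characteristic zero. Our setting is as follows.
\begin{equation}\label{eq:setting}
\framebox{\begin{tabular}{c@{\quad}l}
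$k$&an algebraically closed field of characteristic $0$.\\
$\FF$&the function field of a smooth projective curve $B/k$.\\
$A/\FF$&an abelian variety of dimension $g$.\\
$\hhat$&the canonical height on $A(\overline\FF)$, normalized over $\FF$,\\
&attached to a symmetric ample line bundle.\\
$D$&the degree $[\FF(P):\FF]$ of a point $P\in A(\overline\FF)$.
\end{tabular}}
\end{equation}
The \emph{toric rank} at a place always refers to a semistable model over a finite extension. For non-isotrivial elliptic curves, the following is \cite[Conjecture~1]{Sil}.

\begin{conjecture}[Lehmer Conjecture for an Abelian Variety over a Function Field]\label{conj}
There is a $c>0$ such that $\hhat(P)\ge c/D$ for all $P\in A(\overline\FF)$ with $\hhat(P)>0$.
\end{conjecture}

\begin{theorem}\label{thm:lehmer}
Keep the notation \eqref{eq:setting}.

\textup{(a)} Conjecture~\ref{conj} is true if all simple factors of $A_{\overline\FF}$ have dimension at least $7$. More generally, it is true if each simple factor $A'$ satisfies one of the following conditions:
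\begin{itemize}
\item $\dim A'\ge7$;
\item $\dim A'\ge5$, and some place has toric rank $0<r<\dim A'$;
\item some place has toric rank $0<r<\frac12\dim A'$;
\item $A'$ has potential good reduction everywhere.
\end{itemize}

\textup{(b)} For every $A$, points of positive height satisfy $\hhat(P)\gg D^{-2}$. If $A_{\overline\FF}$ has no elliptic factor, they satisfy $\hhat(P)\gg D^{-3/2}$.
\end{theorem}

We deduce this from an estimate which often goes well beyond Conjecture~\ref{conj}. It involves an invariant $\alpha$ of the monodromy representation (Definition~\ref{def:alpha}).

\begin{theorem}\label{thm:main}
Let $A$ be geometrically simple, with a place of toric rank $r\ge1$, and put
\[
\theta=\max\left\{\frac{4(r+1)(r+2)}{(5r+7)\,g},\ \frac4\alpha\right\}.
\]
For every $\e>0$ there is a $c>0$ such that
\[
\hhat(P)\ge c\,D^{-\theta-\e}\quad\text{for all non-torsion $P\in A(\overline\FF)$.}
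\]
We always have $\theta\le2r/g$. Further, $\theta\le24/17$ if $g\ge2$, and $\theta\le48/49$ if $g\ge7$. If the monodromy group is Zariski dense in $\operatorname{Sp}_{2g}$, then $\theta\le(r+1)/g$.
\end{theorem}

No hypothesis is made on the endomorphisms of $A$, and the monodromy group may have infinite index in the integer points of its Zariski closure.

\begin{remark}
Here is the idea of the proof. Put $\delta=\hhat(P)^{1/2}$. In a complex fiber, the $D$ conjugates of $P$ form a set which is invariant under monodromy up to a mean error $O(\delta)$. A place of bad reduction supplies a unipotent monodromy transformation $u$, and by traveling deep into the cusp we can apply $u^n$ with an error of only about $n\delta$. Hence the conjugates contain long approximate arithmetic progressions. We show that these progressions overlap very little, unless the conjugates cluster around torsion points with small orbits. Such clustering is incompatible with the ampleness of the Hodge bundle. An entropy count then bounds $D$ from below. The alternative between spreading out and approaching torsion points is familiar from \cite{BFLM}.
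\end{remark}

\begin{remark}
Our method does not settle Conjecture~\ref{conj} for the simple factors of dimension at most $6$ that are missing from the list in Theorem~\ref{thm:lehmer}(a), and it does not reach the exponent $1/g$. It requires characteristic zero, and we do not compute the constants.
\end{remark}

Section~\ref{sec:notation} introduces Betti coordinates, and Section~\ref{sec:monodromy} collects facts about monodromy. The progressions are constructed in Section~\ref{sec:transport}. Section~\ref{sec:torsion} rules out clustering, and Section~\ref{sec:diophantine} turns this into a Diophantine property of the conjugates. The theorems are proved in Section~\ref{sec:proofs}. Two group-theoretic lemmas are proved in Appendices~\ref{app:orbits} and~\ref{app:alpha}.

\section{Notation}\label{sec:notation}

Except in the proof of Theorem~\ref{thm:lehmer}, we assume that $A$ is as in Theorem~\ref{thm:main}. Then $A$ is not isotrivial, so non-torsion points have positive height.

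We may take $k=\CC$. Indeed, $A$ and its polarization are defined over a countable algebraically closed field of constants. We fix an embedding of that field in $\CC$, and for each $P$ extend it to a countable algebraically closed field of constants over which $P$ is defined. Isogenies, changes of polarization and finite extensions of $\FF$ affect only the constants. So we assume that $A$ is principally polarized and semistable, and that the group $G$ below is connected.

Let $B^\circ\subset B$ be the locus of good reduction; the other points are the \emph{cusps}. Let $V_\ZZ$ be the first homology of a fiber, $V=V_\ZZ\otimes\QQ$, and $T=V_\RR/V_\ZZ$. Let $\Gamma\subset\operatorname{Sp}(V_\ZZ)$ be the monodromy group, with a fixed finite symmetric set of generators. Its Zariski closure is $G$, with Lie algebra $\fg$. The distance to $0$ on a torus is written $\|\cdot\|$.

Near a cusp of toric rank $r$ take a local parameter $\exp(2\pi\sqrt{-1}\,\zeta)$, with $\zeta=\xi+\sqrt{-1}\,y$. The fibers have the standard form
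\[
\CC^g/(\ZZ^g+\Omega\ZZ^g),\qquad
\Omega=\zeta\begin{pmatrix}S&0\\0&0\end{pmatrix}+\Omega_0,
\]
where $S$ is a positive definite integral $r\times r$ matrix and $\Omega_0$ is holomorphic at the cusp. We scale the parameter so that $y\ge\frac12$ is a small disc on which $Y=\im\Omega$ is comparable to $\operatorname{diag}(yI_r,I_{g-r})$. The coordinate $z\in\CC^g$ trivializes the Lie algebra $\Lie A$ of the N\'eron model. We split vectors as $z=(z',z'')$, with $z'$ of length $r$.

The \emph{Betti coordinates} $(p,q)\in\RR^{2g}$ are defined by $z=p+\Omega q$. The local monodromy is $u=1+N$, where
\[
N(p',p'',q',q'')=(Sq',0,0,0).
\]
Unless we say otherwise, $u$ and $N$ refer to the place in Theorem~\ref{thm:main}, and we use these coordinates to identify $V_\ZZ$ with $\ZZ^{2g}$. Put $W=NV$.

Let $P$ be non-torsion, let $C\to B$ be the covering of degree $D$ corresponding to $\FF(P)$, and put
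\[
\delta=\hhat(P)^{1/2},\qquad \ell=\log(1/\delta).
\]
The coordinates of $P$ are multivalued functions on $C$. The form
\[
\eta=dp+\Omega\,dq=dz-(d\Omega)q
\]
has type $(1,0)$, say $\eta=\eta_\zeta\,d\zeta$. Put $E={}^t\overline{\eta_\zeta}\,Y^{-1}\eta_\zeta$, and make the same definition in the other charts of $B^\circ$. Then $E\,d\xi\,dy$ is the pullback of the Betti form, whose integral computes the height \cite{CGHX,GV}. We need only the inequality
\begin{equation}\label{eq:energy}
\frac1D\iint_C E\,d\xi\,dy\ll\delta^2.
\end{equation}
Implied constants never depend on $P$. Over compact subsets of $B^\circ$ we have $|\nabla p|^2+|\nabla q|^2\ll E$. Near a cusp, the real and imaginary parts of $\eta$ give
\begin{equation}\label{eq:gradient}
y|\nabla q'|^2+|\nabla q''|^2+|\nabla p''|^2\ll E,\qquad
|\nabla p'|^2\ll(y+\xi^2/y)E.
\end{equation}

Let $\bar E$ be the average of $E$ over the $D$ sheets. By \eqref{eq:energy} there is a circle $y=y_0\in[1,2]$ around our cusp, free of branch points, with $\int_0^1\bar E\,d\xi\ll\delta^2$. Let
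\[
x_1,\dots,x_D\in T
\]
be the Betti coordinates of the conjugates of $P$ over $o=\sqrt{-1}\,y_0$. We write $\EE$ for the average over $i\in\{1,\dots,D\}$.

From now on $P$ runs through a sequence with $\delta\to0$. \emph{Almost all} $i$ means all but $o(D)$ of them.

\section{The Monodromy Group}\label{sec:monodromy}

The first lemma assembles known facts.

\begin{lemma}\label{lem:monodromy}
\textup{(a)} The group $G$ is semisimple, $V$ is irreducible, and the $\Gamma$-conjugates of $N$ span $\fg$. Each irreducible constituent of $V_\CC$ is a minuscule representation of a single simple factor of $\fg_\CC$.

\textup{(b)} The Hodge bundle $(\Lie A)^\vee$ is ample on $B$.

\textup{(c)} If a real algebraic representation of $G$ has no nonzero fixed vector, then its projective space carries no $\Gamma$-invariant probability measure.
\end{lemma}

\begin{proof}
(a) By \cite[\S\S4.2, 4.4]{Del71}, $G$ is semisimple, and $\End_\Gamma V$ has a Hodge structure whose rational $(0,0)$-classes form $\End(A)\otimes\QQ$ and include the center. So the center is a field, and the irreducible constituents $V_j$ of $V_\CC$ are Galois conjugate. Thus $N$ is nonzero on every $V_j$, and no $V_j$ is unitary.

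By \cite[Proposition~1.13]{Del87} we have $V_\CC=\bigoplus V_j\otimes U_j$ as complex variations of Hodge structure, with $U_j$ constant. Each $V_j$ has at least two Hodge types, and $V$ has only two. Hence each $U_j$ has one. It follows that $\End_\Gamma V=\End(A)\otimes\QQ$. This is a division algebra, so $V$ is irreducible.

The group $G$ is normal in the generic Mumford--Tate group \cite{Andre}. So by \cite[\S1.3]{Del79}, at most one noncompact simple factor of $G_\RR$ acts nontrivially on $V_j$, and it acts through a minuscule representation. Choose a $\QQ$-simple factor of $\fg$ in which $N$ has a nonzero component. All of its real factors are noncompact, and one of them acts on each $V_j$. Any other $\QQ$-simple factor would also have a noncompact real factor, because $\Gamma$ is integral and Zariski dense. So there is no other, and (a) follows.

(b) The Hodge bundle is the sum of an ample bundle and a bundle coming from a unitary local subsystem \cite{Kollar}. We have seen that the latter is zero.

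(c) This is a case of Furstenberg's lemma. By Poincar\'e recurrence, a measure invariant under a unipotent transformation is supported on its fixed lines. Apply this to the conjugates of $u$.
\end{proof}

\begin{definition}\label{def:alpha}
Let $Z$ be the center of $\End_\Gamma V$. The \emph{orbit exponent} is
\[
\alpha=[Z:\QQ]\cdot\min_{0\ne v\in V_\CC}\frac{\dim\fg_\CC v}{\dim Z_\CC v}.
\]
\end{definition}

\begin{lemma}\label{lem:alpha}
We have $\alpha\ge2g/r$. Further, $\alpha\ge3$ if $g\ge2$, and $\alpha\ge5$ if $g\ge5$. If $G=\operatorname{Sp}_{2g}$, then $\alpha=2g$.
\end{lemma}

\begin{lemma}\label{lem:orbits}
For $Q\ge1$, let $\Tcal_Q$ be the union of the $\Gamma$-stable subgroups of $T$ of order at most $Q^{2g}$.

\textup{(a)} Distinct points of $\Tcal_Q$ are at distance $\gg Q^{-2}$.

\textup{(b)} The torsion points whose $\Gamma$-orbits have at most $n$ elements lie in a set $\Tcal_Q$ with $Q\ll_\e n^{1/\alpha+\e}$.

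\textup{(c)} The Cayley graph of $\Gamma$ modulo $m$ has diameter $\ll(\log2m)^{O(1)}$.
\end{lemma}

These are proved in Appendices~\ref{app:alpha} and~\ref{app:orbits}, respectively.

\section{Moving the Conjugates Along Paths}\label{sec:transport}

\begin{lemma}\label{lem:transport}
\textup{(a)} For each $\gamma\in\Gamma$ there is a permutation $\sigma_\gamma$ of $\{1,\dots,D\}$ with
\[
\EE\|x_{\sigma_\gamma i}-\gamma x_i\|\ll_\gamma\delta.
\]

\textup{(b)} For each $n\ge1$ there are a permutation $\sigma_n$ and vectors $w_i\in V_\RR$ such that $x_{\sigma_ni}=x_i+nNx_i+w_i$ and
\[
\EE|w_i|\ll n\delta\log2n,\quad
\EE\operatorname{dist}(w_i,W_\RR)\ll n^{1/2}\delta,\quad
\EE|Nw_i|\ll\delta\log2n.
\]
The same holds for any fixed $\Gamma$-conjugate of $(N,W)$.
\end{lemma}

\begin{proof}
The permutations come from lifting loops that avoid the branch points.

(a) Represent $\gamma$ by an immersed closed curve which crosses the annulus $1\le y\le2$, and thicken it to a family of parallel curves. By \eqref{eq:energy}, one of them has $\int\bar E\ll\delta^2$. Join it to $o$ along the circle $y=y_0$ and apply Cauchy--Schwarz.

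(b) By \eqref{eq:energy} we can choose $\xi_1\in[0,1]$ and $y_1\in[2n,3n]$ with
\[
\int_1^\infty\bar E(\xi_1,y)\,dy\ll\delta^2,\qquad
\int_0^1\bar E(\xi,y_1)\,d\xi\ll\delta^2/n.
\]
Follow the polygon with vertices
\[
(0,y_0),\ (\xi_1,y_0),\ (\xi_1,y_1),\ (\xi_1+n,y_1),\ (\xi_1+n,y_0),\ (n,y_0).
\]
Along it we have
\[
\int\bar E\,|d\zeta|\ll\delta^2,\qquad\int|d\zeta|\ll n,\qquad\int y^{-1}|d\zeta|\ll\log2n.
\]
By \eqref{eq:gradient} and Cauchy--Schwarz, the mean changes in $q'$, in $(p'',q'')$, and in $p'$ are $O(\delta\log2n)$, $O(n^{1/2}\delta)$, and $O(n\delta\log2n)$. Passing from the coordinates over $o+n$ to those over $o$ applies $u^n$, which preserves these three bounds. For $\gamma N\gamma^{-1}$, use $\sigma_\gamma\sigma_n\sigma_\gamma^{-1}$.
\end{proof}

\section{Conjugates Near Torsion Points}\label{sec:torsion}

The next result is where we use that $P$ is not torsion. Its proof is a Lelong--Jensen argument, in the spirit of Hwang and To \cite{HT}, with an additional estimate at the cusps.

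\begin{proposition}\label{prop:repulsion}
Let $Q\ge1$ and $\rho_0\ge\delta$ vary with $P$ in such a way that $\rho_0Q^2\to0$. Then $\operatorname{dist}(x_i,\Tcal_Q)>\rho_0$ for almost all $i$.
\end{proposition}

\begin{proof}
Being $\Gamma$-stable, $\Tcal_Q$ defines a subset of every fiber over $B^\circ$. Let $\rho=o(Q^{-2})$, and fix a large number $y_1$.

\Step{1}{An estimate at a cusp}
Work over the region $y\ge y_1$ at any one of the cusps. The local monodromy logarithm maps $\Tcal_Q$ to itself. So by Lemma~\ref{lem:orbits}(a), the distinct values $t$ of the torus-valued coordinate $q'$ on $\Tcal_Q$ are $\gg Q^{-2}$ apart. On the part of $C$ where $q'$ is within a small multiple of $Q^{-2}$ of such a value, put
\[
f=(Y_{11}-RY_{21})(q'-t),\qquad R=Y_{12}Y_{22}^{-1}.
\]
If $z$ is the difference between $P$ and a local section with constant Betti coordinates having $q'=t$, then $z$ is holomorphic and
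\begin{equation}\label{eq:f}
f=\im z'-R\im z''.
\end{equation}
The derivatives of $R$ are $O(e^{-y})$. At a given point we may choose that section to have the same $q''$ as $P$. Differentiating \eqref{eq:f} then gives
\begin{equation}\label{eq:lapf}
|\Delta f|\ll e^{-y}\bigl(E^{1/2}+|q'-t|\bigr).
\end{equation}

Let $\Psi$ be the convex function on Euclidean space which equals $\frac12|w|^2$ for $|w|\le\rho$ and $\rho|w|-\frac12\rho^2$ otherwise. Its gradient is bounded by $\rho$ and its Hessian by $1$. With $\lambda=y/y_1$, put
\[
\Xi=\Psi(f)-\lambda\Psi(f/\lambda).
\]
Then $0\le\Xi\le\frac12\rho^2(\lambda-1)$, with equality on the right when $|f|\ge\rho\lambda$. On the set $|f|\le\rho\lambda$ we have $|q'-t|\ll\rho/y_1$. So $\Xi$ extends by the harmonic function $\frac12\rho^2(\lambda-1)$ to the whole of $C$ over $y\ge y_1$.

Since $\lambda$ is harmonic, on the set $|f|\le\rho\lambda$ we have
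\[
\Delta\Xi\ge|\nabla f|^2\,\mathbf 1_{|f|<\rho}-y_1y\,|\nabla(f/y)|^2-2\rho|\Delta f|.
\]
By \eqref{eq:gradient}, there we also have $y|\nabla(f/y)|^2\ll E+\rho^2y^{-3}$.

The average of $\Xi$ over $\xi$ and over the sheets lies between $0$ and $\frac12\rho^2(y/y_1-1)$. Its derivative is therefore nonnegative at $y_1$, and has lower limit at most $\rho^2/2y_1$ at infinity. Integrating the inequality for $\Delta\Xi$ and using \eqref{eq:energy} and \eqref{eq:lapf}, we obtain
\begin{equation}\label{eq:slab}
\frac1D\iint_{y\ge y_1,\ |f|<\rho}|\nabla f|^2\,d\xi\,dy\ll\frac{\rho^2}{y_1}+y_1\delta^2,
\end{equation}
with a constant independent of $y_1$.

\Step{2}{The global inequality}
By Lemma~\ref{lem:monodromy}(b) there is a function $|\cdot|_*$ on $\Lie A$ over the complete curve $B$ which is homogeneous of degree one, smooth and positive off the zero section, and satisfies
\[
dd^c\log|\cdot|_*\ge\omega
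\]
for a K\"ahler form $\omega$ on $B$. To construct it, use generating sections of a symmetric power of $(\Lie A)^\vee$ twisted by a negative line bundle.

Near a cusp we have $|p+\Omega q|\gg|p|+|q|$ for $0\le\xi\le1$. Hence the lifts of $\Tcal_Q$ to the fibers of $\Lie A$ are $\gg Q^{-2}$ apart, uniformly over $B^\circ$. So at each point of $C$ over $B^\circ$ there is at most one vector $v$ with
\[
|v|_*<3\rho\quad\text{and}\quad P-\exp v\in\Tcal_Q.
\]
Where it exists, $v$ is holomorphic. Its zeros are isolated, because $P$ is not torsion.

Fix a smooth nondecreasing function $\chi$ with $\chi(t)=t-1$ for $t\le0$ and $\chi(t)=0$ for $t\ge\log2$. Let $\varphi=\chi(\log(|v|_*/\rho))$, extended by zero. Then $dd^c\varphi\ge\omega$ where $|v|_*<\rho$. On the shell $\rho\le|v|_*<2\rho$ we have
\[
|dd^c\varphi|\ll\omega+\rho^{-2}|\nabla z|^2\,d\xi\,dy,
\]
where $z$ now denotes the coordinates of $v$ in a fixed finite atlas.

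We have $dz=\eta+(d\Omega)q_v$, where the Betti coordinate $q_v$ of $v$ is $O(\rho)$. Outside the regions $y\ge y_1$, this gives $|\nabla z|^2\ll_{y_1}E+\rho^2$. Inside them it gives $|\nabla z''|^2\ll E+e^{-y}\rho^2$, and then \eqref{eq:f} yields
\[
|f|\ll\rho,\qquad|\nabla z|^2\ll|\nabla f|^2+E+e^{-y}\rho^2.
\]
So \eqref{eq:slab} applies, with a fixed multiple of $\rho$ in place of $\rho$.

Since $\varphi\le0$, the derivatives of its circle averages have nonpositive lower limit at each cusp. Green's formula gives $\int dd^c\varphi\le0$ over $B^\circ$. Writing $\mu(\rho)=D^{-1}\int_{|v|_*<\rho}\omega$, we conclude that
\begin{equation}\label{eq:mu}
\mu(\rho)\le O_{y_1}\bigl(\mu(2\rho)-\mu(\rho)+\delta^2/\rho^2\bigr)+O(1/y_1).
\end{equation}

The function $\mu$ is monotone and uniformly bounded. By the pigeonhole principle we can choose $\rho$ with
\[
\rho/\rho_0\to\infty,\qquad\rho Q^2\to0,\qquad\mu(2\rho)-\mu(\rho)\to0.
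\]
Since $y_1$ is arbitrary, \eqref{eq:mu} shows that $\mu(\rho)\to0$.

Finally, join $o$ to the points of the annulus $1\le y\le2$, first along $y=y_0$ and then vertically. On average over the sheets and the endpoints, the Betti coordinates change by $O(\delta)$. So the proportion of $i$ with $\operatorname{dist}(x_i,\Tcal_Q)\le\rho_0$ is $\ll\mu(\rho)+\delta/\rho$, which tends to $0$.
\end{proof}

\section{A Diophantine Property of the Conjugates}\label{sec:diophantine}

We show that Dirichlet's theorem is essentially sharp for linear images of almost all conjugates.

\begin{proposition}\label{prop:diophantine}
Suppose that $D\le\delta^{-\beta}$ for a fixed $\beta<\alpha/2$. Let $M_1,\dots,M_s:V_\ZZ\to\ZZ^r$ be homomorphisms which together map $V$ onto $\QQ^{rs}$, and let $\e>0$. Then almost all $i$ have the following property: every $a\in\ZZ^s$ with $0<\max|a_j|\le\delta^{-r/(r+s)+\e}$ satisfies
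\[
\|a_1M_1x_i+\dots+a_sM_sx_i\|>\delta^{s/(r+s)}.
\]
\end{proposition}

The property is not invariant under $\Gamma$. To restore the symmetry, we let the $a_j$ be polynomial functions on $G$.

\begin{proof}
We may assume that $\e$ is small in terms of $\alpha$ and $\beta$. Put
\[
\delta_1=\delta^{1-\e/2},\qquad J=\delta_1^{-r/(r+s)},\qquad\rho=J\delta_1,
\]
so that $J^s\rho^r=1$.

\Step{1}{An equivariant family of lattices}
Let $R_L\subset\QQ[G]$ be the space of restrictions of polynomials of degree at most $L$ in the matrix entries. It has the lattice coming from integral polynomials, and $G$ acts on it by right translation. Its dimension $n_L$ is eventually a polynomial in $L$, of positive degree. Fix $L$ and put
\[
\Ecal=R_L^s,\qquad\Fcal=R_{L+1}^r,\qquad d=\dim(\Ecal\oplus\Fcal).
\]
Give $\Ecal$ and $\Fcal$ Euclidean norms for which their lattices have orthonormal bases. The formula
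\[
(a\cdot v)(\gamma)=\sum_ja_j(\gamma)M_j\gamma v
\]
defines an integral $G$-equivariant pairing $\Ecal\times V\to\Fcal$. Let $T_v(a,f)=(a,f+a\cdot v)$. For $x\in V_\RR$ define a norm on $(\Ecal\oplus\Fcal)_\RR$ by
\[
|(a,f)|_x^2=J^{-2}|a|^2+\rho^{-2}|f-a\cdot x|^2.
\]
For a rational subspace $U\subset\Ecal\oplus\Fcal$, let $c_x(U)$ be the logarithm of the covolume of its lattice in this norm.

Fix lifts of the $x_i$ to a bounded subset of $V_\RR$, and fix $\kappa>0$ smaller than both $\e/4$ and $1/(6d^2)$. Steps 2--4 will show that almost all $i$ satisfy
\begin{equation}\label{eq:nosmall}
c_{x_i}(U)>-3d^2\kappa\ell\quad\text{for all $U$.}
\end{equation}

Following a device of Eskin and Margulis \cite{EM}, we add a concave term:
\[
s_x(U)=c_x(U)-\kappa\ell(\dim U)^2,\qquad
\Phi(x)=\min\Bigl\{\min_Us_x(U),\,-2d^2\kappa\ell\Bigr\}.
\]
For $0\le t\le\kappa\ell/2$, call the pair $(i,U)$ \emph{$t$-active} if $s_{x_i}(U)\le\Phi(x_i)+t$. An active pair has $c_{x_i}(U)<0$. If neither of $U,U'$ contains the other, the submodularity of $c_x$ gives
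\[
s_x(U\cap U')+s_x(U+U')\le s_x(U)+s_x(U')-2\kappa\ell.
\]
So for each $i$ the active subspaces form a chain, and there are at most $d+1$ of them.

For a generator $\gamma$, write $x_{\sigma_\gamma i}=\gamma x_i+\lambda+w$, with $\lambda\in V_\ZZ$ and $|w|$ minimal. The \emph{$\gamma$-step} is the bijection
\[
(i,U)\longmapsto(\sigma_\gamma i,\,T_\lambda\gamma U).
\]
Call it \emph{regular} at $i$ if $|w|\le\delta^{1-\e/4}$. By Lemma~\ref{lem:transport}(a), this excludes $O(\delta^{\e/4}D)$ indices. A regular step changes all the numbers $s_{x_i}(U)$, and hence $\Phi(x_i)$, by $O(1)$. So there is a constant $t_0$ such that regular steps and their inverses take $t$-active pairs to $(t+t_0)$-active pairs.

\Step{2}{Invariants of an active pair}
Let $(i,U)$ be active. Let $\Ecal_0$ be the projection of $U$ to $\Ecal$, and let $\Fcal_0=U\cap\Fcal$. Then $U/\Fcal_0$ is the graph of a linear map $\phi:\Ecal_0\to\Fcal/\Fcal_0$. If $\Ecal_0\oplus\Fcal_0$ is not $G$-stable, put $U^\flat=\Ecal_0\oplus\Fcal_0$.

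If it is $G$-stable, the pairing induces an equivariant map
\[
\iota:V\longrightarrow\operatorname{Hom}(\Ecal_0,\Fcal/\Fcal_0).
\]
We claim that $\iota\ne0$. Choose $v_{mj}\in V$ so that $M_jv_{mj}$ is the $m$th basis vector and $M_{j'}v_{mj}=0$ for $j'\ne j$. If $\iota=0$, we obtain a map
\[
\Ecal_0^r\longrightarrow\Fcal_0^s,\qquad
(a^{(1)},\dots,a^{(r)})\longmapsto\Bigl(\sum_ma^{(m)}\cdot v_{mj}\Bigr)_{1\le j\le s}.
\]
It is given by a square matrix over the domain $\QQ[G]$ whose value at the identity is a permutation matrix. So it is injective, and $s\dim\Fcal_0\ge r\dim\Ecal_0$. The covolume of $U$ is then at least $J^{-\dim\Ecal_0}\rho^{-\dim\Fcal_0}\ge1$, contrary to $c_{x_i}(U)<0$.

Since $V$ is irreducible, $\iota$ is injective. Choose a rational equivariant left inverse $\pi$, depending only on $(\Ecal_0,\Fcal_0)$, and put
\[
\tau=\tau(U)=\pi(\phi)\in V,\qquad U^\flat=T_{-\tau}U.
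\]
In both cases a $\gamma$-step replaces $U^\flat$ by $\gamma U^\flat$. In the second case it replaces $\tau$ by $\gamma\tau+\lambda$, and $x_i-\tau$ by $\gamma(x_i-\tau)+w$.

\Step{3}{Few active pairs move}
Let $\Mcal_t$ be the set of $t$-active pairs for which either $U^\flat$ is not $G$-stable, or it is $G$-stable and $|x_i-\tau|>e^{-t}\delta_1$. These sets increase with $t$.

To each pair in $\Mcal_t$ we attach a line. In the first case it is spanned by the Pl\"ucker vector of $U^\flat$ in $\bigwedge(\Ecal\oplus\Fcal)_\RR$ modulo the $G$-fixed vectors. In the second case it is spanned by $x_i-\tau\in V_\RR$. The sum of these two representations has no nonzero fixed vector.

By Lemma~\ref{lem:monodromy}(c) and compactness, there are a constant $c>0$ and finitely many continuous functions $\psi$ on its projective space, bounded by $1$, with the following property. Every probability measure $\nu$ satisfies $|\nu(\psi\circ\gamma)-\nu(\psi)|\ge3c$ for some $\psi$ and some generator $\gamma$.

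After enlarging $t_0$, a regular $\gamma$-step takes $\Mcal_t$ into $\Mcal_{t+t_0}$. It moves the attached line by $\gamma$ up to an error $o(1)$, because $|w|=o(e^{-t}\delta_1)$. Taking for $\nu$ the distribution of the lines attached to $\Mcal_t$, we find that
\[
c\,\#\Mcal_t\le\#\Mcal_{t+t_0}-\#\Mcal_t+O(\delta^{\e/4}D).
\]
Iterate this between $t_1=\kappa\ell/4$ and $\kappa\ell/2$, using $\#\Mcal_t\le(d+1)D$. For some $0<c'\le\e/4$ we get
\begin{equation}\label{eq:fewmove}
\#\Mcal_{t_1}\ll\delta^{c'}D.
\end{equation}

\Step{4}{The remaining pairs}
Call $i$ \emph{quiet} if it occurs in no pair of $\Mcal_{t_1}$. If $i$ is quiet and $(i,U)$ is $t_1$-active, put $s^*(U)=s_\tau(U)$. Since $|x_i-\tau|\le\delta_1$, we have $s^*(U)=s_{x_i}(U)+O(1)$. Moreover $s^*$ is exactly invariant under steps, because the Pl\"ucker vector of $U^\flat$ is fixed by $G$.

Let $\Zcal$ be the set of those pairs for which $s^*(U)$ is minimal for the given quiet $i$ and is at most $-2d^2\kappa\ell$. Every quiet $i$ violating \eqref{eq:nosmall} occurs in $\Zcal$. So it suffices to prove that $\#\Zcal=o(D)$.

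The pairs in $\Zcal$ are $O(1)$-active. Applying a regular step and its inverse, we see that a regular step between quiet indices preserves $\Zcal$. Let $n(\tau)$ count the pairs in $\Zcal$ giving the torsion point $\tau\in T$. By \eqref{eq:fewmove}, every generator $\gamma$ satisfies
\begin{equation}\label{eq:invariant}
\sum_\tau|n(\gamma\tau)-n(\tau)|\ll\delta^{c'}D.
\end{equation}

These torsion points have order at most $\delta^{-O(1)}$. Indeed, $c_{x_i}(U)<0$ bounds the integral Pl\"ucker coordinates of $U$ by $\delta^{-O(1)}$. The vector $\tau$ is the unique solution of the linear equations $X(\phi-\iota(\tau))=0$ for $X\in\fg$, so Cramer's rule applies.

On an orbit $O$ with more than $2(d+1)D$ elements, $n$ vanishes at more than half of the points. Comparing $n$ with its average over $O$ and using Lemma~\ref{lem:orbits}(c), we get
\[
\sum_{\tau\in O}n(\tau)\ll\ell^{O(1)}\sum_\gamma\sum_{\tau\in O}|n(\gamma\tau)-n(\tau)|,
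\]
where $\gamma$ runs over the generators. By \eqref{eq:invariant}, all such orbits together contribute $o(D)$ pairs.

By Lemma~\ref{lem:orbits}(b), the other orbits lie in $\Tcal_Q$ with $Q=\delta^{-\beta/\alpha-\e}$. Since $2\beta<\alpha$ and $\e$ is small, we have $\delta_1Q^2\to0$. Proposition~\ref{prop:repulsion} shows that these orbits also contribute $o(D)$ pairs. This proves \eqref{eq:nosmall}.

\Step{5}{Interpolation}
Since $\Gamma$ is Zariski dense, there is a set $\Sigma\subset\Gamma$ of $n_L$ elements for which evaluation $R_L\to\QQ^\Sigma$ is bijective. For $\gamma\in\Sigma$, choose an integral $e_\gamma\in R_L$ which vanishes at all points of $\Sigma$ except $\gamma$.

Fix $i$ satisfying \eqref{eq:nosmall}. Call $\gamma\in\Sigma$ \emph{bad} if there are $a\in\ZZ^s$ and $f\in\ZZ^r$ with
\[
0<\max|a_j|\le\delta^{-r/(r+s)+\e},\qquad
\Bigl|f-\sum_ja_jM_j\gamma x_i\Bigr|\le2\delta^{s/(r+s)}.
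\]
Let $b$ be the number of bad elements. Let $\Fcal_1\subset\Fcal$ consist of the functions vanishing on $\Sigma$; its dimension is $r(n_{L+1}-n_L)$. Let $U$ be spanned by $\Fcal_1$ and one vector $(e_\gamma a,e_\gamma f)$ for each bad $\gamma$.

These $b$ vectors are independent modulo $\Fcal_1$. The quotient norm on $\Fcal/\Fcal_1$ is equivalent to the norm of the values on $\Sigma$. So modulo $\Fcal_1$, each of the vectors has $|\cdot|_{x_i}$-norm $O(\delta^{\e'})$, where $\e'=\e s/(2r+2s)$. Hence
\[
-3d^2\kappa\ell<c_{x_i}(U)\le r(n_{L+1}-n_L)\ell-b\e'\ell+O(1),
\]
which gives $b\e'\le r(n_{L+1}-n_L)+1$.

For each $\gamma\in\Sigma$ and almost all $i$, Lemma~\ref{lem:transport}(a) shows that $\gamma$ is bad whenever the proposition fails at $\sigma_\gamma i$. Averaging over $i$ and $\Sigma$, the proportion of indices at which it fails is at most
\[
\frac{r(n_{L+1}-n_L)+1}{\e'n_L}+o(1).
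\]
The first term tends to $0$ as $L\to\infty$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bounds for $\theta$ follow from Lemma~\ref{lem:alpha}. Here we use that the first term in the definition of $\theta$ increases with $r$, is at most $(r+1)/g$, and decreases with $g$ when $r=g$.

Suppose that the height bound fails for some $\e$. Then there is a sequence of non-torsion points with $\delta\to0$ and $D\le\delta^{-\beta}$, where $\beta<2/\theta$ is fixed. In particular $\beta<\alpha/2$, so Proposition~\ref{prop:diophantine} applies. From now on $\e$ denotes an arbitrarily small positive number.

\Step{1}{Entropy}
Put $\rho=\delta^{2/(r+2)}$. For a random point $X$ of a torus, let $H(X)$ be $\ell^{-1}$ times the Shannon entropy of the cell containing $X$ in a grid of mesh comparable to $\rho$. This quantity and its conditional versions change by $o(1)$ if we change the grid. The same is true if we move $X$ by $O(\rho)$ outside an event of probability $o(1)$.

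Let $i$ be uniformly distributed and put $x=x_i$. For a rational subspace $U\subset V$, write $x\bmod U$ for the image of $x$ in the quotient torus. After passing to a subsequence, all the limits
\[
h(U)=\lim\bigl(H(x)-H(x\bmod U)\bigr)
\]
exist. We have $h(V)\le\beta$. Lemma~\ref{lem:transport}(a) gives $h(\gamma U)=h(U)$, and the submodularity of entropy gives
\[
h(U+U')+h(U\cap U')\ge h(U)+h(U').
\]

We claim that
\begin{equation}\label{eq:slope}
\frac{h(V)}{2g}\ge\frac{h(U)}{\dim U}\quad\text{for all $U\ne0$.}
\end{equation}
Consider the largest dimension in which the supremum of $h(U)/\dim U$ is approached. If a proper subspace $U$ nearly attains the supremum, choose $\gamma$ with $\gamma U\ne U$. Then $U+\gamma U$ also nearly attains it. So the largest such dimension is $2g$, which proves \eqref{eq:slope}.

We will use the following consequence of the chain rule. Let $X$ have the same law as $x$, and suppose that $X\bmod U$ is within $O(\rho)$ of $x\bmod U$ with probability $1-o(1)$. Then for $U_0\subset U$,
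\begin{equation}\label{eq:coupling}
h(U)-h(U_0)\ge\limsup H(X\bmod U_0\mid i).
\end{equation}

\Step{2}{One progression}
Choose $n$ uniformly among the positive integers up to $\delta^{-r/(r+1)+\e}$, and put $X=x_{\sigma_ni}$. We have $n^{1/2}\delta=o(\rho)$, because $(r+2)^2>4(r+1)$. So by Lemma~\ref{lem:transport}(b), we may apply \eqref{eq:coupling} with $U=W$ and $U_0=0$.

By Proposition~\ref{prop:diophantine} with $s=1$ and $M_1=N$, the points $nNx_i$ are $\delta^{1/(r+1)}$-separated for almost all $i$. With probability $1-o(1)$ we have $X=x_i+nNx_i+o(\delta^{1/(r+1)})$. Also $\rho=o(\delta^{1/(r+1)})$. Thus $i$ and the cell of $X$ determine $n$ with probability $1-o(1)$. Letting $\e\to0$ gives
\begin{equation}\label{eq:one}
h(W)\ge\frac r{r+1}.
\end{equation}

\Step{3}{A fan of progressions}
There is a $\Gamma$-conjugate $N'$ of $N$, with image $W'$, for which $N':W\to W'$ and $N:W'\to W$ are bijective. Indeed, the condition is Zariski open, and it holds for the opposite nilpotent in an $\mathfrak{sl}_2$-triple containing $N$. Then $W\cap W'=0$, and the maps
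\[
M_1=NN',\qquad M_2=NN'N
\]
together take $W\oplus W'$ onto $W^2$. Let $\sigma'_n$ be the permutations which Lemma~\ref{lem:transport}(b) attaches to $N'$.

Put $J=\delta^{-r/(r+2)+\e}$ and $K=\lfloor J^{1/2}\rfloor$, so that $J\delta=\rho\delta^\e$. Choose $1\le m\le K$ and $1\le n\le J/2$ uniformly and independently, and put
\[
X=x_{\sigma'_n\sigma_mi},\qquad t_m=M_1x_{\sigma_mi},\qquad t'_m=M_2x_{\sigma_mi}.
\]
By Lemma~\ref{lem:transport}(b), we may apply \eqref{eq:coupling} with $U=W+W'$ and $U_0=W$. By the same lemma, with probability $1-o(1)$ we have
\begin{gather}
NX=Nx_i+nt_m+o(\rho),\label{eq:fan}\\
t_m=M_1x_i+mM_2x_i+O(K\delta\ell^2),\qquad t'_m=M_2x_i+O(\delta\ell^2).\label{eq:directions}
\end{gather}
Call $m$ \emph{good} for $i$ if \eqref{eq:directions} holds and $\sigma_mi$ has the property in Proposition~\ref{prop:diophantine} for $(M_1,M_2)$. For almost all $i$, all but $o(K)$ values of $m$ are good.

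Fix such an $i$. For good $m,m'$ we count the pairs $(n,n')$ satisfying
\begin{equation}\label{eq:collision}
\|nt_m-n't_{m'}\|\le\rho/4.
\end{equation}
If $m=m'$, then $n=n'$. Let $m\ne m'$, and suppose that two solutions differ by $(a,b)$ with $|b|\le K$. By \eqref{eq:directions},
\[
t_{m'}=t_m+(m'-m)t'_m+O(K\delta\ell^2).
\]
Therefore
\[
\|(a-b)t_m-b(m'-m)t'_m\|\le\rho/2+O(K^2\delta\ell^2)\le\rho.
\]
Both coefficients have absolute value at most $J$. Since $m$ is good, they vanish, and so $a=b=0$. Thus \eqref{eq:collision} has $O(J/K)$ solutions.

Altogether there are $O(JK)$ solutions $(m,n,m',n')$ with $m,m'$ good. So two independent choices of $(m,n)$ with $m$ good put $nt_m$ in the same cell of diameter at most $\rho/4$ with probability $O(1/JK)$. Shannon entropy is at least minus the logarithm of this probability. By \eqref{eq:fan} and $NW=0$, we get
\[
H(X\bmod W\mid i)\ge H(NX\mid i)-o(1)\ge\ell^{-1}\log(JK)-o(1).
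\]
Applying \eqref{eq:coupling} and letting $\e\to0$ gives
\begin{equation}\label{eq:two}
h(W+W')-h(W)\ge\frac{3r}{2(r+2)}.
\end{equation}

Since $\dim(W+W')=2r$, the inequalities \eqref{eq:slope}, \eqref{eq:one} and \eqref{eq:two} yield
\[
\beta\ge h(V)\ge\frac gr\left(\frac r{r+1}+\frac{3r}{2(r+2)}\right)
=\frac{(5r+7)\,g}{2(r+1)(r+2)}\ge\frac2\theta.
\]
This contradicts the choice of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lehmer}]
After a finite extension of $\FF$, the variety $A$ is isogenous to a product of semistable, geometrically simple factors. The height of $P$ is comparable to the sum of the heights of its projections, and these have degree at most $D$. So we may assume that $A$ is semistable and geometrically simple.

Suppose that $A$ has good reduction everywhere. The symmetric line bundle extends to a rigidified bundle $\mathcal L$ on the abelian scheme, with $[2]^*\mathcal L\cong\mathcal L^{\otimes4}$. Then $D\hhat(P)=\deg P^*\mathcal L$ is an integer, so $\hhat(P)>0$ implies $\hhat(P)\ge1/D$.

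Otherwise Theorem~\ref{thm:main} applies. It gives $\theta<1$ if $g\ge7$ or $r<g/2$. If $g\ge5$ and $r<g$, then Lemma~\ref{lem:alpha} gives
\[
\theta\le\max\left\{\frac{4g+4}{5g+2},\,\frac45\right\}<1.
\]
This proves (a). For (b), we have $\theta\le24/17<3/2$ if $g\ge2$. The case $g=1$ is Silverman's bound $\hhat(P)\gg D^{-2}$ for non-isotrivial elliptic curves \cite[Theorem~2]{Sil}.
\end{proof}

\appendix

\section{Orbits of Torsion Points}\label{app:orbits}

In this appendix $p$ denotes a prime. We write $G(p^b)$ for the principal congruence subgroups of $G(\ZZ_p)$, and $\fg_p$ for the integral matrices in $\fg\otimes\QQ_p$. We use two theorems about finitely generated integral groups with semisimple Zariski closure.
\begin{itemize}
\item \emph{Strong approximation} \cite{Nori}. The profinite closure of $\Gamma$ in $\operatorname{GL}_{2g}(\widehat\ZZ)$ contains a product of open subgroups $K_p\subset G(\ZZ_p)$ of bounded index, with $K_p\supset G(p)$ for almost all $p$.
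\item \emph{Super-approximation} \cite[Theorem~1]{SG}. For fixed $b$, the Cayley graphs of $\Gamma$ modulo $n^b$, with $n$ squarefree, are expanders. In particular their diameters are $O_b(\log2n)$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:orbits}]
(a) The difference of two points of $\Tcal_Q$ lifts to a $\Gamma$-stable lattice of covolume at least $Q^{-4g}$. Fix elements $\gamma_j\in\Gamma$ spanning the image of $\QQ[\Gamma]$ in $\End V$. If $v\ne0$ lies in the lattice, then the $\gamma_jv$ span $V$. So the covolume is $\ll|v|^{2g}$.

(b) Let $\Ocal$ be the ring of integers of $Z$, and put $\alpha'=\alpha/[Z:\QQ]$. Passing to a commensurable lattice, we may assume that $V_\ZZ$ is $\Ocal$-stable. Let $\fa\subset\Ocal$ be the annihilator of the torsion point $\tau$. Then $\tau$ lies in the $\Gamma$-stable group $\fa^{-1}V_\ZZ/V_\ZZ$, whose order is $\Norm(\fa)^{2g/[Z:\QQ]}$. So it suffices to show that
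\begin{equation}\label{eq:orbit}
\#\Gamma\tau\gg_\e\Norm(\fa)^{\alpha'-\e}.
\end{equation}

We have $\#\Gamma\tau\ge\prod_p\#K_p\tau_p$. Identify the $p$-part $\tau_p$ with a vector $v\in V_\ZZ\otimes\ZZ_p$ modulo $\fa$. This vector is primitive at each $\fp$ above $p$ dividing $\fa$. Let $O_b$ be its $K_p$-orbit modulo $\fa+p^b\Ocal$. The fibers of $O_{b'}\to O_b$ all have the same size.

The inequality $\dim\fg v\ge\alpha'\dim Zv$ persists modulo all but finitely many $p$, by the Nullstellensatz. For large $p$ and $b\ge1$, the fiber of $O_{b+1}\to O_b$ through $v$ contains $v+p^b\fg_pv$. So it has at least
\[
\prod_{\fp\mid p,\ \fp^{b+1}\mid\fa}\Norm(\fp)^{\alpha'}
\]
elements. For $b=0$ the same bound holds up to a constant. Indeed, $\#G(\ZZ/p\ZZ)\gg p^{\dim G}$, while the stabilizer of a vector $\bar v$ modulo $p$ has bounded degree and codimension at least $\dim\fg\bar v$. Thus $\#K_p\tau_p\gg\Norm(\fa_p)^{\alpha'}$, uniformly in large $p$.

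For each of the remaining primes we use layers of a fixed large thickness $h$. For large $b$, the fiber of $O_{b+h}\to O_b$ again contains $v+p^b\fg_pv$. Project $v$ to the sum of its components at those $\fp$ for which $\fa_\fp\subset p^{b+h}\Ocal_\fp$. On this projection the map $X\mapsto Xv$ has rank at least $\alpha'\sum[Z_\fp:\QQ_p]$. Primitive vectors form a compact set, so some minor of at least that size has bounded valuation. The fiber therefore has at least
\[
c_p\,p^{h\alpha'\sum[Z_\fp:\QQ_p]}
\]
elements, with $c_p>0$ independent of $h$. Taking $h$ large gives $\#K_p\tau_p\gg_\e\Norm(\fa_p)^{\alpha'-\e}$. Multiplying over $p$ proves \eqref{eq:orbit}.

(c) This is the Solovay--Kitaev argument; compare \cite{GS}. Let $n$ be the product of the primes dividing $m$, and let $\Delta(b)$ be the diameter of $\Gamma$ modulo $\gcd(m,n^b)$. Fix an integral basis $X_j$ of $\fg$. Since $\fg$ is perfect, there is a $b_0\ge2$ such that for all $p$,
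\[
K_p\supset G(p^{b_0})\quad\text{and}\quad p^{b_0}\fg_p\subset\sum_j[X_j,\fg_p].
\]
For $b\ge b_0$, each element of $G(p^{2b+b_0})$ is therefore congruent modulo $p^{3b}$ to a product of commutators
\[
\prod_j\bigl[\exp(p^bX_j),\exp(p^bY_j)\bigr],\qquad Y_j\in\fg_p.
\]
Modulo $p^{3b}$, these depend only on their entries modulo $p^{2b}$. By strong approximation, the entries can be approximated in $\Gamma$ at all $p\mid m$ simultaneously. Hence
\[
\Delta(3b)\le(1+4\dim G)\,\Delta(2b+b_0).
\]
Iterating from a fixed large value of $b$, where super-approximation applies, gives $\Delta(b)\ll b^{O(1)}\log2n$. Now take $b=\lceil\log_22m\rceil$.
\end{proof}

\section{Lower Bounds for the Orbit Exponent}\label{app:alpha}

\begin{proof}[Proof of Lemma~\ref{lem:alpha}]
The last assertion is clear. Let $d_0$ be the least value of $\dim\fg_\CC v$ for $v\ne0$. It is attained in an irreducible constituent $V_1$ of $V_\CC$.

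Put $e=[Z:\QQ]$, and let $e_0$ be the number of simple factors of $\fg_\CC$. By Lemma~\ref{lem:monodromy}(a), each factor acts on $e/e_0$ of the $e$ isotypic components. Since $\dim Z_\CC v$ is the number of nonzero isotypic components of $v$, we have
\[
\alpha\ge e_0d_0.
\]

Take $v\in V_1$ with $\dim\fg_\CC v=d_0$, and put $W_1=NV_1$. The constituents are Galois conjugate, so $\dim W_1/\dim V_1=r/2g$. For generic $\gamma\in G(\CC)$, the space $\fg_\CC v\cap\gamma W_1$ contains the nonzero vector $\gamma N\gamma^{-1}v$. Hence the product of the orthogonal projections onto $\fg_\CC v$ and $\gamma W_1$ has trace at least $1$. Average over a maximal compact subgroup, using an invariant inner product. Schur's lemma gives $d_0r/2g\ge1$, and so $\alpha\ge2g/r$.

It remains to examine the case $e_0d_0\le4$. The closed orbit in $\mathbb P(V_1)$ is then a minuscule variety of dimension $d_0-1\le3$. So $V_1$ is the standard representation of $\mathfrak{sl}_{d_0}$ or $\mathfrak{sp}_4$, up to duality. Thus $e/e_0\le2$, with equality possible only for $\mathfrak{sl}_3$ and $\mathfrak{sl}_4$.

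Let $m^2$ be the dimension of $\End_\Gamma V$ over $Z$. Then $2g=emd_0$. The dimension $d_0/m$ of $V$ over this division algebra is at least $2$, since $N$ is a nonzero nilpotent. The possibilities are:
\begin{itemize}
\item $d_0=2$, with $g=e_0\le2$ and $\alpha\ge2g$;
\item $d_0\in\{3,4\}$, with $g\le4$ and $\alpha\ge3$;
\item $\fg_\CC=\mathfrak{sl}_4$, with $e=m=2$ and $g=8$.
\end{itemize}
In the last case, a nonzero vector together with a nonzero covector has an orbit of dimension $7$. So $\alpha\ge\min\{2\cdot4,7\}=7$.
\end{proof}

\end{document}
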